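# Non-failure of slender Newtonian threads in three-dimensional Stokes flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** A periodic viscous thread is pulled along its axis. We describe it by the three-dimensional Stokes equations with a free boundary and no surface tension, and ask whether it can break at a finite elongation. For the one-dimensional Trouton model the answer is known to be negative. We prove the same for the Stokes equations, for all sufficiently slender threads with two planes of symmetry. The cross-sections may vary along the thread and may contain holes. The solution stays smooth under every elongation, the smallest area obeys a sharp algebraic lower bound, and the one-dimensional model is accurate to second order uniformly in time. Generic necks converge to a universal profile.

**Keywords:** viscous thread; ductile failure; free boundary Stokes equations; Trouton model; Saint-Venant principle; global existence.

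**Mathematics Subject Classification:** 35Q35; 35R35; 76D07; 76D27.

## 1. Introduction

Glass fibres are made by pulling a hot preform until it is many thousand times longer than it was. The same force acts across every section, so the thinnest parts thin fastest and small irregularities grow into necks. In some materials a neck closes at a finite elongation, without any help from surface tension. This is called ductile failure. In microstructured optical fibres one also wants the pattern of holes to survive the stretching.

Molten glass is a Newtonian fluid of very high viscosity, and its motion is a free boundary problem for the Stokes equations. For a slender thread of unit viscosity this problem is usually replaced by the model of Trouton [19] and of Matovich and Pearson [13],
$$
\partial_tA+\partial_x(A\bar u)=0,\qquad 3A\,\partial_x\bar u=F(t). \tag{1}
$$
Here $A$ is the area of the section, $\bar u$ the mean axial velocity and $F$ the tension. Formal derivations are given by Schultz and Davis [17] and by Dewynne, Ockendon and Wilmott [4]. The latter found that a non-circular section keeps its shape at leading order. Higher-order corrections are computed in [11].

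Hassager, Kolte and Renardy [12] concluded, from finite element computations and a one-dimensional analysis, that Newtonian filaments do not undergo ductile failure. For (1) this is now a theorem. Global existence was proved by Feireisl, Laurençot and Mikelić [6], who used the fact that $\partial_x\log A$ is transported, and by Hagen and Renardy [10], who used a Lagrangian formula for $A$. When surface tension is added, the one-dimensional model can break in finite time [16].

Less is known in three dimensions. Stokes free boundary problems have a local theory (see for instance [9]), and a linearized problem for periodic jets without surface tension is solved in [2]. The collapse of a uniform filament is excluded in [3]. We know of no proof of non-failure for the three-dimensional equations, even for axisymmetric threads. It would not follow from convergence to (1) at bounded strain. The strain is unbounded, the ratio of the largest area to the smallest generally tends to infinity, and the neck eventually becomes smaller than any fixed error bound.

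We prove non-failure for slender periodic threads with two planes of symmetry (Theorem 3), and we determine the limiting shape of a generic neck (Theorem 4). The idea is to propagate a bound on the second derivative of $A$ with respect to volume. This bound prevents $A$ from vanishing at finite length, and it forces the thread to be most slender where it is thinnest. Its propagation loses derivatives. We recover them from the stretching, which damps the $k$-th axial derivative of the shape at a rate proportional to $k$, whereas the nonlocal response of the fluid is bounded independently of $k$. Damping of high derivatives by an expanding flow is familiar from the study of self-similar blow-up, for example [14].

## 2. Stretching a periodic thread without surface tension

Points of $\mathbb R^3$ are written $(x,X)\in\mathbb R\times\mathbb R^2$, vectors are written $u=(u_1,u_\perp)$, and $e=(1,0,0)$. Let $\Gamma\subset O(2)$ be a compact group containing two distinct reflections. Invariant scalar functions and equivariant maps are called *symmetric*. The only symmetric infinitesimal rigid motions are the multiples of $e$.

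Fix a bounded, connected, $\Gamma$-invariant open set $\omega\subset\mathbb R^2$ with smooth boundary. Put $Z=\mathbb R\times\omega$.

**Definition 1.** A *thread of period $L$* is a smooth symmetric map $Y:\bar Z\to\mathbb R^2$, $L$-periodic in $x$, such that every $Y(x,\cdot)$ is an orientation-preserving embedding. It occupies the domain $\Omega=\{(x,Y(x,y)):(x,y)\in Z\}$.

With $\mathbb T=\nabla u+\nabla u^T-pI$ and $w(t,x,y)=u(t,x,Y(t,x,y))$, the equations are
$$
\operatorname{div}\mathbb T=0,\quad \operatorname{div}u=0\ \text{ in }\Omega(t),\qquad \mathbb Tn=0\ \text{ on }\partial\Omega(t), \tag{2}
$$
$$
u(t,x+L,X)=u(t,x,X)+\dot L\,e,\qquad p(t,x+L,X)=p(t,x,X), \tag{3}
$$
$$
\partial_tY+w_1\partial_xY=w_\perp,\qquad Y|_{t=0}=Y_0 . \tag{4}
$$
A *solution* is a smooth family of threads of period $L(t)$ together with smooth symmetric $u,p$ satisfying (2)–(4). We remove axial translations by requiring $w_1(t,0,y_0)=0$ at a fixed $y_0\in\omega$. The tension $F=\int_{Y(t,x,\omega)}\mathbb T_{11}\,dX$ does not depend on $x$. Either $L(t)$ or $F(t)$ is prescribed.

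The initial thread has an arbitrary period $L_0$ and satisfies
$$
\|\partial_x^jY_0(x,\cdot)\|_{C^3(\bar\omega)}\le\Lambda\varepsilon^{\min\{j,3\}}\quad(0\le j\le N),\qquad
|Y_0(x,y)-Y_0(x,y')|\ge\frac{|y-y'|}{\Lambda}. \tag{5}
$$
Here $\Lambda$ is given, while $N$ will be large and $\varepsilon$ small in terms of $\omega$ and $\Lambda$. Two classes of data qualify:

- $Y_0(x,y)=\mathcal Y(\varepsilon x,y)$, for any fixed thread $\mathcal Y$ and all small $\varepsilon$. After a dilation, this is $\mathcal Y$ squeezed transversally by the factor $\varepsilon$.
- All symmetric periodic perturbations of the cylinder $Y_0=y$ that are small in $C^{N+3}$.

Let $A(t,x)$ be the area of the section and $\bar u(t,x)$ the mean of $u_1$ over it. Define the size and the shape of the section by
$$R=\sqrt A,\qquad \psi=Y/R .$$
The first equation in (1) is exact. We use the volume coordinate $m=\int_{x_0(t)}^xA\,dx'$, where $\dot x_0=\bar u(t,x_0)$ and $x_0(0)=0$. The volume $M$ of a period is constant, and
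$$
\partial_x=A\,\partial_m,\qquad \partial_t|_mA=-A\,\partial_x\bar u,\qquad L=\int_0^M\frac{dm}A. \tag{6}
$$
We also put $\tau=\frac13\int_0^tF\,dt'$. A subscript $\tau$ always denotes the derivative at fixed $m$.

### 2.1 Bounds suggested by the one-dimensional model

For (1) we have $A_\tau=-1$. Hence $A_m=\partial_x\log A$ is constant along trajectories, as in [6], and so is $A_{mm}$. The next lemma shows what the latter fact is worth. Its first inequality is Glaeser's [8].

**Lemma 1.** *Let $A(m)>0$ be $M$-periodic with $|A_{mm}|\le K\varepsilon^2$, and let $L=\int_0^Mdm/A$. Then*
$$
A_m^2\le2K\varepsilon^2A,\qquad \min A\ge c(K)\min\{M/L,\ (\varepsilon L)^{-2}\}. \tag{7}
$$

*Proof.* For every $h$ we have $0<A(m+h)\le A(m)+hA_m(m)+K\varepsilon^2h^2/2$. The discriminant gives the first inequality. Within distance $\sqrt{\min A}/\varepsilon$ of a minimum point, $A\le(1+K/2)\min A$. Therefore $(1+K/2)L\min A\ge\min\{M,2\sqrt{\min A}/\varepsilon\}$. ∎

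The slope $\partial_xR=\frac12A^{1/2}A_m$ is thus controlled by
$$\rho=\varepsilon A,$$
which plays the role of a local aspect ratio. In three dimensions we shall find $A_\tau=-1-b$ with $b$ of order $\rho^2$. However, $b$ may vary over axial distances of order $R$, and two $m$-derivatives then cost a factor $A^{-3}$. The resulting bound $\varepsilon^2/A$ for $\partial_\tau A_{mm}$ just fails to be integrable as $A\to0$. Section 5 gains the missing positive power of $\rho$.

## 3. Short time existence of smooth solutions

The Stokes system is linear, so changing the tension only changes the clock. We first take $F\equiv3$, so that $t=\tau$. The classical facts (A1)–(A4) used below are stated in the Appendix.

**Theorem 1.** *For every thread $Y_0$ there is a unique maximal solution with $F\equiv3$, defined on an interval $[0,\tau_*)$, and $dL/d\tau>0$. If $\tau_*<\infty$, then at least one of the following is unbounded: $L$, the Lipschitz constants of $Y(\tau,x,\cdot)^{-1}$, or the norm of $w$ in $C^{2,1/2}([0,L]\times\bar\omega)$. For a prescribed smooth $L(t)$ there is at most one solution.*

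*Proof.* Following Ebin and Marsden [5], we write the problem as an ordinary differential equation for the particle positions.

**STEP 1.** For $n\ge2$ let $\mathcal O_n$ be the set of symmetric $C^{n,1/2}$ embeddings $\Phi(\xi,y)$ of $\bar Z$ in $\mathbb R^3$ such that
$$\det\nabla\Phi>0,\qquad\partial_\xi\Phi_1>0,\qquad\Phi(\xi+L_0,y)=\Phi(\xi,y)+Le\ \text{ for some }L.$$
This is an open subset of a Banach space. Each $\Phi$ determines $Y$ through $Y(\Phi_1,y)=\Phi_\perp$.

Consider symmetric solenoidal fields on $\Phi(Z)$ with $u(\cdot+Le)=u+\ell e$ for some $\ell\in\mathbb R$. Among them, minimize
$$\tfrac14\int|\nabla u+\nabla u^T|^2-3\ell,$$
the integral being over one period. By Korn's inequality there is a minimizer, unique up to a multiple of $e$. It solves (2) with tension $3$, and $6\ell=\int|\nabla u+\nabla u^T|^2>0$.

Pull the Stokes system back to $Z$ by the Piola transform, and append the mean tension and the normalization as equations. This gives a linear operator between Hölder spaces that do not depend on $\Phi$. The only compatibility condition on symmetric data is that the total axial load vanish. The operator is invertible by the Lax–Milgram lemma and (A3), and its coefficients are smooth functions of $\nabla\Phi$. Hence $\mathcal V(\Phi)=u\circ\Phi$ is a smooth vector field on $\mathcal O_n$, and $\ell(\Phi)$ is smooth.

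**STEP 2.** Solutions with $F\equiv3$ correspond to solutions of $\dot\Phi=\mathcal V(\Phi)$ with $\Phi(0)=(\xi,Y_0)$. Picard's theorem applies in each $\mathcal O_n$.

Differentiating the pulled-back system once and using (A3) gives
$$\|\mathcal V(\Phi)\|_{C^{n+1,1/2}}\le C\big(1+\|\Phi\|_{C^{n+1,1/2}}\big),$$
with $C$ locally bounded on $\mathcal O_n$. The maximal time is therefore independent of $n$, and the solution is smooth. For prescribed $L(t)$ the equation is $\dot\Phi=\dot L\,\mathcal V(\Phi)/\ell(\Phi)$, so uniqueness holds there too.

**STEP 3.** Suppose that $\tau_*<\infty$ and that the three quantities are bounded. Gronwall's lemma applied to $\dot\Phi=w(\tau,\Phi_1,y)$ bounds $\Phi$ and $\dot\Phi$ in $C^{2,1/2}$ on a period. It also bounds $\log\partial_\xi\Phi_1$, whose time derivative is $\partial_xw_1$. Thus $\Phi$ has a limit in $\mathcal O_2$ as $\tau\to\tau_*$, which contradicts maximality. ∎

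## 4. The Stokes system in a slowly varying thread

In this section time is fixed. We measure axial distance in units of the local radius:
$$
ds=\frac{dx}R,\qquad \theta=\partial_xR=\partial_s\log R,\qquad \Psi(s,y)=(x,Y(x,y)).
$$
Then $\nabla\Psi=RB$, where
$$
B=\begin{pmatrix}1&0\\ \zeta_1&\nabla_y\psi\end{pmatrix},\qquad \zeta_1=\partial_xY=\psi_s+\theta\psi .
$$
Put $J=\det B$. We have $\int_\omega J\,dy=1$, $B^{-T}e=e$, and Piola's identity $\operatorname{div}(A\operatorname{cof}B)=0$.

We represent a velocity and a pressure by a triple $W=(a,U,P)$, defined by
$$
u\circ\Psi=V(s)e+\frac UR,\qquad\int_\omega U_1\,dy=0,\qquad a=RV_s,\qquad P=A\,p\circ\Psi .
$$
The scaled gradient $A(\nabla u)\circ\Psi$ and the Piola stress are
$$
\mathbf G=a\,e\otimes e+(\nabla U-\theta\,U\otimes e)B^{-1},\qquad \Pi=(\mathbf G+\mathbf G^T-PI)\operatorname{cof}B .
$$
With $\nu$ the outer normal of $Z$, define
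$$
\mathcal LW=\Big(\operatorname{div}\Pi,\ \operatorname{tr}\mathbf G,\ \Pi\nu|_{\partial Z},\ \int_\omega\Pi_{11}\,dy\Big).
$$
System (2) with tension $F$ reads $\mathcal LW=(0,0,0,F)$.

Let $Z_s=(s-1,s+1)\times\omega$, and let $|\cdot|_{n,s}$ be the $C^{n,1/2}$ norm on $\bar Z_s$, or on its lateral boundary. Put
$$
[W]_s=|a|_{1,s}+|U|_{2,s}+|P|_{1,s},\qquad [(f,g,h,\phi)]_s=|f|_{0,s}+|g|_{1,s}+|h|_{1,s}+|\phi|_{1,s}.
$$
The next estimate is a form of Saint-Venant's principle. The energy method behind it goes back to Toupin [18].

**Lemma 2.** *Given $K_1\ge1$, there are $\eta\in(0,1)$ and $C_1$, depending only on $\omega$ and $K_1$, with the following property. Suppose that for all $s$*
$$
|\psi|_{2,s}\le K_1,\qquad|\psi(s,y)-\psi(s,y')|\ge|y-y'|/K_1,\qquad|\theta|_{1,s}\le\eta .
$$
*Then every smooth, periodic, symmetric $W$ with $\int_\omega U_1\,dy=0$ satisfies*
$$
[W]_s\le C_1\sup_{s'}e^{-\eta|s-s'|}[\mathcal LW]_{s'}. \tag{8}
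$$

*Proof.* Write $\mathcal LW=(f,g,h,\phi)$ and $\mathbf E=\mathbf G+\mathbf G^T$. After a translation and a dilation by $1/R(s)$, the restrictions of $\Psi$ to the cells $Z_s$ lie in a $C^1$-compact family of symmetric embeddings. The rigid motion nearest in $L^2$ to a symmetric field is symmetric, hence a multiple of $e$. So (A1) gives
$$
\|a\|_{L^2(Z_s)}+\|U\|_{H^1(Z_s)}\le C\|\mathbf E\|_{L^2(Z_s)}. \tag{9}
$$
The constant is uniform by compactness, since the inequality is stable under $C^1$-small changes of a symmetric embedding.

Let $\operatorname{div}\xi=P$ on $Z_s$ as in (A2), and put $\varphi=A(s)(A\operatorname{cof}B)^{-T}\xi$. By Piola's identity, $\operatorname{cof}B:\nabla\varphi=(A(s)/A)P$. Testing $\operatorname{div}\Pi=f$ with $\varphi$ gives
$$
\|P\|_{L^2(Z_s)}\le C\big(\|\mathbf E\|_{L^2(Z_s)}+[\mathcal LW]_s\big). \tag{10}
$$

Now let $\chi=e^{-3\eta|s-s_0|}$. We have
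$$\Pi:(a\,e\otimes e+\nabla U-\theta\,U\otimes e)=J\big(\tfrac12|\mathbf E|^2-Pg\big).$$
Multiplying by $\chi$ and integrating by parts, we obtain
$$
\int_Z\chi J\big(\tfrac12|\mathbf E|^2-Pg\big)=\int_{\mathbb R}\chi a\phi+\int_{\partial Z}\chi\,h\cdot U-\int_Z\chi f\cdot U-\int_Z(\chi'+\theta\chi)\,U\cdot\Pi e .
$$
Square (9) and (10) and integrate them against $\chi(s)\,ds$. Since $|\chi'+\theta\chi|\le4\eta\chi$, the last integral above is at most
$$C\eta\Big(\int_Z\chi|\mathbf E|^2+\int_{\mathbb R}\chi[\mathcal LW]_s^2\,ds\Big).$$
The other terms are handled by the trace inequality and Young's inequality. For small $\eta$ we conclude that
$$
\int_Z\chi\big(a^2+|U|^2+|\nabla U|^2+P^2\big)\le C\int_{\mathbb R}\chi[\mathcal LW]_s^2\,ds\le\frac C\eta\sup_s e^{-2\eta|s-s_0|}[\mathcal LW]_s^2 .
$$
Applying (A3) to $u-V(s_0)e$ in the dilated cell around $s_0$ gives (8). ∎

Trouton's flow corresponds to $W^0=(1,-\frac12\hat\psi,-1)$, where $\hat\psi=(0,\psi)$. Since $B=e\otimes e+\nabla\hat\psi+\theta\hat\psi\otimes e$, for this triple
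$$
\mathbf G=\tfrac32e\otimes e-\tfrac12I+\theta\,\hat\psi\otimes e,\qquad
\Pi=\big(3e\otimes e+\theta(e\otimes\hat\psi+\hat\psi\otimes e)\big)\operatorname{cof}B .
$$
It is solenoidal and has tension exactly $3$.

From now on the solution with $F=3$ is represented by $W^0+W$, so that $W=(a,U,P)$ denotes the correction. Using Piola's identity we find $\mathcal LW=\mathcal F=(f,0,h,0)$, with
$$
f=J\big(4\theta e-(\theta_s-3\theta^2)\hat\psi\big),\qquad
h=\big((3\psi_s+2\theta\psi)\cdot\mathbf n\big)e+\theta(\zeta_1\cdot\mathbf n)\hat\psi, \tag{11}
$$
where $\mathbf n=(\operatorname{cof}\nabla_y\psi)\nu_\perp$.

Put $\bar U=\int_\omega U_1J\,dy$. Then $w_1-\bar u=(U_1-\bar U)/R$ and $w_\perp=(U_\perp-\frac12\psi)/R$. Equations (4) and (6) become
$$
A_\tau=-1-b,\qquad b=a+\bar U_s-\theta\bar U, \tag{12}
$$
$$
\psi_\tau=H/A,\qquad H=U_\perp-(U_1-\bar U)\zeta_1+\tfrac12b\psi . \tag{13}
$$

## 5. Existence up to infinite length under constant tension

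We write $\|\cdot\|$ for the $C^{2,1/2}(\bar\omega)$ norm on a single section.

**Theorem 2.** *There are $N$, $\varepsilon_0>0$, $\gamma\in(0,1)$ and $C$, depending only on $\omega$ and $\Lambda$, such that the following holds. If (5) holds with $\varepsilon\le\varepsilon_0$, then the solution of Theorem 1 satisfies, on $[0,\tau_*)$,*
$$
A\le C,\qquad A_\tau\le-\tfrac12,\qquad|A_\tau+1|+A\|\psi_\tau\|\le C\varepsilon^2A^2, \tag{14}
$$
$$
|A_{mm}|\le C\varepsilon^2,\qquad|\partial_\tau A_{mm}|\le C\varepsilon^{2+\gamma}A^{\gamma-1}. \tag{15}
$$
*Moreover $\tau_*\le C$, and $\min A\to0$ and $L\to\infty$ as $\tau\to\tau_*$.*

*Proof.* Let $k\ge5$ be an integer, to be fixed in Step 6. Put
$$N=k+3,\qquad\gamma=\frac1{2k-4},\qquad q_j=\partial_s^j(\log R,\psi).$$
In particular $q_1=(\theta,\psi_s)$.

The dependence of constants on $k$ is essential. **Constants $C_0$ depend only on $\omega$ and $\Lambda$, while constants $C$ may also depend on $k$.** The parameter $\varepsilon$ is small in terms of all of them. The notation $v=O(\rho^\lambda)$ means that $|v|_{2,s}\le C\rho(s)^\lambda$ for all $s$.

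Consider a time interval, starting at $0$, on which
$$
A\le K,\quad|A_{mm}|\le K\varepsilon^2,\quad\|\psi_m\|\le K\varepsilon,\quad A\|\psi_{mm}\|\le K\varepsilon^2,\quad\|\psi(\tau,m)-\psi(0,m)\|\le\varepsilon, \tag{16}
$$
$$
|q_k|_{2,s}\le\rho(s)^{5/2}. \tag{17}
$$
By (5) we can choose $K=K(\omega,\Lambda)$ so that the first four bounds hold initially with $K/2$. Initially we also have $A\ge1/C_0$ and $|q_k|_{2,s}\le C\varepsilon^3$. So the interval is nontrivial. We shall improve every inequality in (16) and (17).

**STEP 1. The geometry.** Since $\partial_s=A^{3/2}\partial_m$,
$$
\theta=\tfrac12A^{1/2}A_m,\quad\theta_s=\theta^2+\tfrac12A^2A_{mm},\quad\psi_s=A^{3/2}\psi_m,\quad\psi_{ss}=A^3\psi_{mm}+3\theta\psi_s .
$$
Lemma 1 and (16) give $\|q_1\|\le C_0\rho$ and $\|q_2\|\le C_0\rho^2$. In particular $|\partial_s(1/\rho)|\le C_0$. Hence $\rho$ changes by at most a factor $2$ within distance $\rho^{-1/2}$ of any point.

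Apply (A4) to $q_2$ on an interval of length $\rho^{-\gamma}$. With (17) we get, for $2\le j\le k$,
$$
\|q_j\|\le C\big(\rho^{2+(j-2)\gamma}+\rho^{5/2-(k-j)\gamma}\big)=2C\rho^{2+(j-2)\gamma}.
$$
For any function $v$,
$$|v|_{2,s}\le C_0\Big(\sup_{|s'-s|\le1}\|v(s')\|+|v_s|_{2,s}\Big).$$
Descending induction from $j=k$ therefore yields
$$
q_1=O(\rho),\qquad q_2=O(\rho^2),\qquad q_j=O(\rho^{2+\gamma})\quad(3\le j\le k), \tag{18}
$$
and also $|\psi|_{2,s}\le C_0$. The last bound in (16) shows that the maps $\psi(s,\cdot)$ have inverses with Lipschitz constant at most $C_0$.

Thus Lemma 2 applies with $K_1$ independent of $k$. We have $|\partial_s\log\rho|\le\eta/3$ for small $\varepsilon$. So for $0\le\lambda\le3$ and every triple $\widetilde W$ as in that lemma,
$$
\sup_s\rho^{-\lambda}[\widetilde W]_s\le C_0\sup_s\rho^{-\lambda}[\mathcal L\widetilde W]_s. \tag{19}
$$

**STEP 2. The velocity.** The coefficients of $\mathbf G$ and $\Pi$ are smooth functions of $(\psi,\nabla\psi,\theta)$. By (18), their first $s$-derivative is at most $C\rho$ in the norm $|\cdot|_{1,s}$. Their $s$-derivatives of orders $2,\dots,k$ are at most $C\rho^2$. Hence, for $1\le j\le k$,
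$$
[\mathcal L\partial_s^jW-\partial_s^j\mathcal F]_s\le C\rho\,[\partial_s^{j-1}W]_s+C\rho^2\sum_{i\le j-2}[\partial_s^iW]_s .
$$
Leibniz' rule in (11) gives
$$
[\mathcal F]_s\le C\rho,\qquad[\partial_s\mathcal F]_s\le C\rho^2,\qquad[\partial_s^j\mathcal F]_s\le C_0|q_{j+1}|_{1,s}+C\rho^3\quad(2\le j\le k).
$$
The constant $C_0$ comes from the terms in which all $j$ derivatives fall on $\theta$, $\theta_s$ or $\psi_s$ in the linear part of (11). These terms carry no binomial factor. Note also that $|q_{k+1}|_{1,s}\le C_0|q_k|_{2,s}$.

Each $\partial_s^jW$ satisfies the hypotheses of Lemma 2. By (19) and induction on $j$,
$$
[W]_s\le C\rho,\qquad[\partial_sW]_s\le C\rho^2,\qquad[\partial_s^jW]_s\le C\rho^{2+\gamma}\quad(2\le j\le k), \tag{20}
$$
$$
[\partial_s^kW]_s\le(C_0+C\varepsilon^{1/2})\rho^{5/2}. \tag{21}
$$

Only $U_1$ is really of first order. To see this, split $W$ into $W'=(a,(0,U_\perp),P)$ and $W''=(0,U_1e,0)$. Let $\mathcal L^\flat$ be obtained from $\mathcal L$ by deleting $\theta$, $\psi_s$ and all $s$-derivatives. By (18) and (20), $\mathcal L-\mathcal L^\flat$ applied to $W'$ or to $W''$ has norm at most $C\rho^2$.

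For $\mathcal L^\flat$, the matrices $\mathbf G$ and $\Pi$ of $W'$ are block diagonal, and those of $W''$ are block off-diagonal. So $\mathcal L^\flat W''$ consists only of the axial components of the volume force and of the traction, and these components of $\mathcal L^\flat W'$ vanish. All the other components of $\mathcal F$ have norm at most $C\rho^2$, by (11). Hence $[\mathcal LW']_s\le C\rho^2$, and (19) gives
$$
[W']_s\le C\rho^2. \tag{22}
$$

**STEP 3. The low derivatives.** Inserting (18), (20) and (22) in the definitions of $b$ and $H$, we get
$$
|b|+|b_s|+\|H\|+\|H_s\|\le C\rho^2,\qquad|b_{ss}|+\|H_{ss}\|\le C\rho^{2+\gamma}.
$$
This proves (14). Now differentiate (12) and (13), using $\partial_m=A^{-3/2}\partial_s$ and $\partial_m^2=A^{-3}(\partial_s^2-3\theta\partial_s)$. We obtain
$$
|\partial_\tau A_{mm}|\le C\varepsilon^{2+\gamma}A^{\gamma-1},\qquad\|\partial_\tau\psi_m\|\le C\varepsilon^2A^{-1/2},\qquad\|\partial_\tau\psi_{mm}\|\le C\varepsilon^{2+\gamma}A^{\gamma-2}.
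$$
Since $A_\tau\le-\frac12$, we may integrate at fixed $m$ with $d\tau\le2|dA|$. The changes since time $0$ are then at most

- $C\varepsilon^{2+\gamma}$ for $A_{mm}$;
- $C\varepsilon^2$ for $\psi$ and $\psi_m$;
- $C\varepsilon^{2+\gamma}A^{\gamma-1}$ for $\psi_{mm}$.

As $A$ decreases, all bounds in (16) hold with their right-hand sides multiplied by $3/4$.

**STEP 4. The equation for the highest derivative.** Define
$$\zeta_j=R^{j-1}\partial_x^jY,\qquad\mathcal D=A(\partial_\tau|_x+w_1\partial_x),\qquad\sigma=a+\partial_sU_1-\theta U_1 .$$
Then
$$
A\,\partial_xw_1=1+\sigma,\qquad\mathcal D\log R=-\tfrac12(1+b)+\theta(U_1-\bar U)=-\tfrac12+O(\rho). \tag{23}
$$
We shall use the identity
$$
R^{j-n}\partial_x^j(R^nv)=\big(\partial_s+(n-j+1)\theta\big)\cdots(\partial_s+n\theta)\,v. \tag{24}
$$

By (18) and (20), each of $\theta,\psi_s,\sigma,U$ is $O(\rho)$, and its $s$-derivatives of orders $1,\dots,k-1$ are $O(\rho^2)$. A product of three such factors is therefore $O(\rho^3)$. So is a product of two, if one of them is differentiated. Thus (24) gives $\zeta_1=O(\rho)$, $\zeta_j=O(\rho^2)$ for $2\le j\le k$, and
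$$
\zeta_k=\partial_s^k\psi+\psi\,\partial_s^{k-1}\theta+O(\rho^3). \tag{25}
$$

Conversely, $\zeta_k$ controls $q_k$. The normalized section has area one, so $\oint_{\partial\omega}\psi\wedge d\psi=2$. Differentiate this $k$ times in $s$. The two extreme terms are equal after an integration by parts, and the others are $O(\rho^3)$. In the latter, the $C^{2,1/2}$ norm in $s$ of $d\,\partial_s^i\psi$, $1\le i\le k-1$, is bounded by means of $q_i$ and $q_{i+1}$. Hence $\oint\partial_s^k\psi\wedge d\psi=O(\rho^3)$, and (25) gives
$$2\partial_s^{k-1}\theta=\oint_{\partial\omega}\zeta_k\wedge d\psi+O(\rho^3).$$
Using (25) once more,
$$
|q_k|_{2,s}\le C_0|\zeta_k|_{2,s}+C\rho^3. \tag{26}
$$

Differentiate (4) $k$ times in $x$ and multiply by $R^{k+1}$:
$$
\mathcal D\zeta_k=(k-1)\zeta_k\,\mathcal D\log R+R^{k+1}\partial_x^k\Big(\frac{U_\perp-\frac12\psi}R\Big)-\sum_{i=1}^k\binom ki\big(R^{i+1}\partial_x^iw_1\big)\zeta_{k+1-i}.
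$$
By (24) and (25), the middle term equals $\partial_s^kU_\perp-\frac12\zeta_k+\psi\,\partial_s^{k-1}\theta+O(\rho^3)$. By (23) and (24), the factor $R^{i+1}\partial_x^iw_1$ is $1+O(\rho)$ for $i=1$, is $O(\rho)$ for $i=2$, and is $O(\rho^2)$ for $3\le i\le k$. Therefore
$$
\mathcal D\zeta_k=-\frac{3k}2\zeta_k+\partial_s^kU_\perp+\psi\,\partial_s^{k-1}\theta+O(\rho^3).
$$
Put $\Xi=\rho^{-5/2}\zeta_k$. From (17), (21), (23) and (25) we obtain
$$
\mathcal D\Xi=-\frac{3k-5}2\,\Xi+S,\qquad|\Xi|_{2,s}+|S|_{2,s}\le C_0. \tag{27}
$$
At time $0$ we have $|\Xi|_{2,s}\le C\varepsilon^{1/2}$.

**STEP 5. Damping.** By (23),
$$
\mathcal D\partial_sv=\partial_s\mathcal Dv-2\theta\,\mathcal Dv-\big(\tfrac32+O(\rho)\big)\partial_sv,\qquad\mathcal D\nabla_yv=\nabla_y\mathcal Dv-(\nabla_yU_1)\,\partial_sv .
$$
Let $\Xi^\beta$ be a derivative of $\Xi$ in $(s,y)$ of order at most two. It follows that
$$
\mathcal D\Xi^\beta=-\lambda_\beta\Xi^\beta+S^\beta,\qquad\lambda_\beta\ge\frac{3k-5}2\ge k,\qquad|S^\beta|_{0,s}\le C_0+C\varepsilon,
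$$
with $\lambda_\beta$ constant. Along a characteristic, $\dot x=w_1$ with $y$ fixed, $\mathcal D$ acts as $A\,d/d\tau$. Hence, for each component,
$$
|\Xi^\beta|\le C_0/k+C\varepsilon^{1/2}. \tag{28}
$$

For the Hölder seminorm take two distinct characteristics, with current positions $Q=(s,y)$ and $Q'=(s',y')$. Put $\delta=|s-s'|+|y-y'|$. From $s-s'=\int_{x'}^xdx/R$ and (12),
$$
\frac d{d\tau}(s-s')=\int_{s'}^s\frac{3(1+b)}{2A}\,ds+\frac{U_1-\bar U}A\bigg|_{Q'}^{Q}.
$$
The integral has the sign of $s-s'$. So, while $\delta\le1$, we have $A\dot\delta\ge-C\varepsilon\delta$ almost everywhere. We also have $|1-A(Q)/A(Q')|\le C\varepsilon\delta$.

The quotient $\Delta=|\Xi^\beta(Q)-\Xi^\beta(Q')|/\delta^{1/2}$ therefore satisfies
$$
A\dot\Delta\le-(k-C\varepsilon)\Delta+C_0+C\varepsilon\qquad\text{while }\delta\le1 .
$$
When $\delta\ge1$, it is bounded by twice the right-hand side of (28). Consequently $\Delta\le C_0/k+C\varepsilon^{1/2}$ at all times, and
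$$
|\Xi|_{2,s}\le C_0/k+C\varepsilon^{1/2}. \tag{29}
$$

**STEP 6. Conclusion.** By (26) and (29),
$$|q_k|_{2,s}\le(C_0/k+C\varepsilon^{1/2})\rho^{5/2}.$$
Fix $k$ with $C_0/k\le\frac14$, and then take $\varepsilon_0$ small. Now (17) holds with the factor $\frac12$. By continuity, (16), (17) and all their consequences hold on $[0,\tau_*)$. This proves (14) and (15), and $A_\tau\le-\frac12$ gives $\tau_*\le2K$.

Suppose that $A$ stayed bounded away from zero. Then $L$ would be bounded by (6), the inverse Lipschitz constants by (16), and $w$ by (18) and (20). This contradicts Theorem 1. Hence $\min A$ decreases to $0$, and Lemma 1 forces $L\to\infty$. ∎

## 6. Global existence for a prescribed length

We can now prove the main result.

**Theorem 3.** *Given $\omega$ and $\Lambda$, there are $N$, $\varepsilon_0>0$ and $C$ with the following property. Let $Y_0$ be a thread of period $L_0$ satisfying (5) with $\varepsilon\le\varepsilon_0$. Let $L:[0,\infty)\to[L_0,\infty)$ be any smooth function with $L(0)=L_0$. Then (2)–(4) has a unique solution, defined and smooth for all $t\ge0$. For all $t$,*
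$$
\min A(t,\cdot)\ge C^{-1}\min\big\{L_0/L(t),\ (\varepsilon L(t))^{-2}\big\}, \tag{30}
$$
$$
|3A\,\partial_x\bar u-F|\le C\varepsilon^2A^2|F|, \tag{31}
$$
$$
\Big|A(t,m)-A(0,m)+\frac13\int_0^tF\,dt'\Big|+\|\psi(t,m)-\psi(0,m)\|\le C\varepsilon^2. \tag{32}
$$

*Proof.* By Theorems 1 and 2, the period of the solution with tension $3$ is a smooth bijection $[0,\tau_*)\to[L_0,\infty)$ with positive derivative. Let $\tau(t)$ be the time at which it equals $L(t)$. Evaluate that solution at $\tau(t)$, and multiply its velocity and pressure by $\dot\tau(t)$. This gives a global solution with $F=3\dot\tau$. Uniqueness is part of Theorem 1.

Estimate (30) follows from Lemma 1, (15) and $M\ge L_0/C$. Estimate (31) is (14) combined with (6). Integrating (14) gives (32). ∎

The first term in (30) is attained, up to a constant, by a cylinder. The next theorem shows that the second is attained by generic slender threads.

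**Theorem 4.** *Let $\mathcal Y$ be a thread whose area has exactly one point of global minimum per period, and assume that this minimum is nondegenerate. Let $Y_0(x,y)=\mathcal Y(\varepsilon x,y)$ with $\varepsilon$ sufficiently small. Then there is $\kappa>0$ with the following properties.*

*(i) If $L(t)\to\infty$ and $x_{\min}(t)$ is a minimum point of $A(t,\cdot)$, then*
$$
L(t)^2A\big(t,x_{\min}(t)+zL(t)\big)\longrightarrow\frac{\pi^2}{\kappa\cos^2\pi z}\qquad\text{locally uniformly for }|z|<\tfrac12 .
$$

*(ii) Under a constant tension $F>0$, the solution exists up to a time $T=\frac3F\big(\min A(0,\cdot)+O(\varepsilon^2)\big)$, and*
$$
L(t)\sim\pi\big(\kappa F(T-t)/3\big)^{-1/2}\qquad\text{as }t\to T .
$$

*Proof.* It is enough to treat $F=3$. Write $A(0,m)=\mathcal A(\varepsilon m)$. The function $\mathcal A$ does not depend on $\varepsilon$, and it has one nondegenerate global minimum per period.

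Since $A_\tau\le-\frac12$ and $A>0$, we have $A\ge(\tau_*-\tau)/2$. By (15),
$$|\partial_\tau A_{mm}|\le C\varepsilon^{2+\gamma}(\tau_*-\tau)^{\gamma-1}.$$
Together with (14), this shows that $A(\tau,\cdot)$ converges in $C^2$ to a limit $A_*$ as $\tau\to\tau_*$. It also shows that $A+\tau$, as a function of $\varepsilon m$, stays within $C\varepsilon^\gamma$ of $\mathcal A$ in $C^2$.

For small $\varepsilon$, therefore, $A(\tau,\cdot)$ has one minimum point $m(\tau)$ per period, and $m(\tau)$ converges to a point $m_*$ with $\kappa:=\frac12A_*''(m_*)>0$. Write $\alpha(\tau)=\min A(\tau,\cdot)$. On the period centred at $m(\tau)$ we have $A\ge\alpha+c(m-m(\tau))^2$, with $c>0$ independent of $\tau$.

Put $m=m(\tau)+r\sqrt{\alpha/\kappa}$. Since $\alpha\to0$, we have $A/\alpha\to1+r^2$ locally uniformly in $r$. Dominated convergence in $dx=dm/A$ gives
$$
\sqrt{\kappa\alpha}\,(x-x_{\min})\to\arctan r,\qquad\sqrt{\kappa\alpha}\,L\to\pi .
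$$
Eliminating $r$ proves (i).

By (14), $|\alpha'+1|\le C\varepsilon^2\alpha^2$ almost everywhere. Hence $\alpha\sim\tau_*-\tau$ and $\tau_*=\alpha(0)+O(\varepsilon^2)$, which proves (ii). ∎

**Remark.** The symmetry is used to exclude bending and twisting, which would add rigid modes to (9). Threads without symmetry, threads that are not slender, and the effects of end plates and of inertia are not covered by these results.

## 7. Appendix

We collect the classical results used above.

**(A1) Korn's inequality** [15]. If $D$ is a bounded connected Lipschitz domain and $r$ is the $L^2$-projection of $u$ on the infinitesimal rigid motions, then
$$\|u-r\|_{H^1(D)}\le C(D)\|\nabla u+\nabla u^T\|_{L^2(D)}.$$

**(A2) The divergence equation.** For $P\in L^2((-1,1)\times\omega)$ there is $\xi\in H^1$, vanishing on $\{\pm1\}\times\omega$, with $\operatorname{div}\xi=P$ and $\|\xi\|_{H^1}\le C(\omega)\|P\|_{L^2}$. For $P$ of mean zero this is Bogovskii's theorem [20, Section III.3]. In general one first subtracts a multiple of the divergence of a fixed smooth field that vanishes at the ends and has nonzero lateral flux.

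**(A3) Schauder estimates** [1, 7]. Let $n\ge2$, and let $\Phi$ be a $C^{n,1/2}$ embedding of $[-2,2]\times\bar\omega$. Let $(u,p)\in H^1\times L^2$ solve $\operatorname{div}\mathbb T=f$ and $\operatorname{div}u=g$ in its image, with traction $h$ on the lateral boundary. Then
$$
\|u\|_{C^{n,1/2}}+\|p\|_{C^{n-1,1/2}}\le C\big(\|f\|_{C^{n-2,1/2}}+\|g\|_{C^{n-1,1/2}}+\|h\|_{C^{n-1,1/2}}+\|u\|_{H^1}+\|p\|_{L^2}\big),
$$
where the norms on the left are taken on $\Phi([-1,1]\times\bar\omega)$. The constant depends only on $n$, $\omega$, $\|\Phi\|_{C^{n,1/2}}$ and the Lipschitz constant of $\Phi^{-1}$.

**(A4) Interpolation.** Let $v$ be a $C^n$ function on an interval of length $l$, with values in a Banach space. Taylor's formula gives, for $0\le j\le n$,
$$\sup\|v^{(j)}\|\le C(n)\big(l^{-j}\sup\|v\|+l^{\,n-j}\sup\|v^{(n)}\|\big).$$
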